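\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathsf{one}}
\newcommand{\zero}{\mathsf{zero}}
\newcommand{\sm}{\mathsf{small}}
\newcommand{\lrg}{\mathsf{large}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{{\bf Uncomputability of Approximation Thresholds for\\ Satisfiable Constraint Satisfaction Problems}}
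\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider how well a constraint satisfaction problem can be approximated on instances promised to be satisfiable. Without this promise the question has a general answer: assuming the Unique Games Conjecture, the best ratio is the integrality gap of a semidefinite program, and it can be computed to any accuracy from the description of the problem.

We prove that no such answer exists for satisfiable instances. Given a Turing machine $M$ and $\eta>0$, we construct a problem with two variables per constraint and payoffs in $\{0,1-\eta,1\}$ that behaves as follows. If $M$ does not halt, then rounding a linear program achieves value $1-\eta$ on every satisfiable instance. If $M$ halts, then it is NP-hard to distinguish satisfiable instances from instances of value at most $\eta$. Thus, unless ${\rm P}={\rm NP}$, the approximation threshold cannot be computed within any additive error smaller than $1/2$. The hardness proof starts from the recent $d$-to-$1$ theorem with perfect completeness. Its main component is a PCP verifier that stores unbounded integers as winding numbers and checks their sums and products with constant soundness.
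\end{abstract}

\section{Introduction}

\subsection{Problem statement}
Following Raghavendra~\cite{Rag08}, we specify a constraint satisfaction problem (CSP) $\Gamma$ by a finite domain and a finite list of payoff functions, each mapping tuples of domain elements to rational numbers in $[0,1]$. An instance applies these functions to tuples of variables, with positive weights that sum to $1$. Its value is the largest weighted payoff of an assignment, and it is \emph{satisfiable} if its value is $1$. The \emph{approximation threshold} $\alpha(\Gamma)$ is the supremum of all $s\le 1$ such that satisfiable instances can be distinguished in polynomial time from instances of value less than $s$. We ask whether $\alpha(\Gamma)$ can be determined from $\Gamma$.

It is convenient to work with a promise version as well. A \emph{template} $(\bA,\bB)$ is a pair of finite relational structures with the same relation symbols, such that $\bA$ maps homomorphically to $\bB$~\cite{BBKO}. Given weighted constraints that can all be satisfied in $\bA$, the task is to satisfy as much weight as possible in $\bB$. For example, when $\bA$ and $\bB$ are both the $k$-clique, this is the Maximum $k$-Colorable Subgraph problem.

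\subsection{Previous results}
Raghavendra~\cite{Rag08} proved that, under the Unique Games Conjecture~\cite{Khot02}, the best approximation ratio for a CSP on general instances equals the integrality gap of a basic semidefinite program. Raghavendra and Steurer~\cite{RS09} showed that this gap can be computed to any given accuracy. A proof of the conjecture was announced this year~\cite{UG}. Khot, Tulsiani and Worah~\cite{KTW} asked whether approximation resistance is decidable. That question concerns the exact value of a threshold which can already be approximated arbitrarily well.

These results do not determine $\alpha(\Gamma)$. Linear equations modulo $2$ are easy when satisfiable, although a random assignment cannot be beaten when they are almost satisfiable~\cite{Has01}. Guruswami and Sinop~\cite{GS} used Khot's $2$-to-$1$ conjecture to obtain nearly tight hardness for Maximum $k$-Colorable Subgraph, and pointed out the lack of any general theory for satisfiable instances. Bhangale, Khot and Minzer~\cite{BKM1,BKM5} have since developed a program toward such a theory for predicates, based on combining semidefinite programming with Gaussian elimination. Whether a finite CSP can be solved exactly in polynomial time is decidable, assuming ${\rm P}\ne{\rm NP}$, by the dichotomy theorem~\cite{Bul,Zhuk}. Very recently, the $d$-to-$1$ conjecture with perfect completeness was proved for $d=4$ by Fei, Minzer and Wang~\cite{FMW}, and for $d=2$ in~\cite{2to1}.

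The earlier work closest to ours is that of Larrauri~\cite{Lar}. He encoded tilings in the solutions of the linear and affine relaxations, and proved that it is undecidable whether one of these relaxations solves a given promise CSP exactly. His theorem concerns particular algorithms and involves no approximation gap.

\subsection{Our results}
We show that the halting problem separates templates that can be solved perfectly from templates that can hardly be approximated at all.

\begin{theorem}\label{thm:promise}
There is an algorithm that, given a Turing machine $M$ and a rational $\eta\in(0,1/2)$, outputs a template $(\bA,\bB)$ with binary relations and the following properties.
\begin{enumerate}
\item If $M$ does not halt, then there is a polynomial size linear program that is feasible for every instance satisfiable in $\bA$, and whose rational solutions can be rounded in expected polynomial time to assignments satisfying all constraints in $\bB$.
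\item If $M$ halts, then it is NP-hard to distinguish instances satisfiable in $\bA$ from instances of value at most $\eta$ in $\bB$.
\end{enumerate}
\end{theorem}

This gives the answer to our question.

\begin{theorem}\label{thm:main}
Given $M$ and $\eta$, one can compute a CSP $\Gamma$ of arity two, with payoffs in $\{0,1-\eta,1\}$, such that $\alpha(\Gamma)\ge 1-\eta$ if $M$ does not halt, while it is NP-hard to distinguish value $1$ from value at most $\eta$ if $M$ halts. Consequently, unless ${\rm P}={\rm NP}$, no algorithm computes $\alpha(\Gamma)$ within a fixed additive error smaller than $1/2$.
\end{theorem}

The difficulty is the size of the gap. If a computation of length $T$ is written out as a chain or grid of local constraints, a prover can abandon it at the cost of an $O(1/T)$ fraction of the constraints. We need a loss that is independent of $T$, using a template that is fixed before $T$ is known.

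We replace the computation by a Diophantine system. The prover must attach integers to certain long code queries and show that their ratios do not solve the system. If a solution exists, the reduction picks the densities of the queries so that the ratios are forced to solve it. Three ideas let a finite alphabet support this arithmetic.
\begin{itemize}
\item An integer $n$ is stored as a table with values on the circle, which winds $n$ times as the density of the query grows from $0$ to $1$. Approximate linear identities between tables imply exact identities between their winding numbers.
\item In a {\sc No} instance, a bounded integer table that is exactly additive on most tests has total zero. This yields a test for multiplication.
\item Comparisons between identically distributed queries tell the prover how large the integers must be, without that size appearing in the template.
\end{itemize}
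We use linearity testing~\cite{BLR}, the product test of Harrow and Montanaro~\cite{HM}, and Hyers' doubling argument~\cite{Hyers}. Winding numbers have appeared before in hardness proofs for graph homomorphism problems~\cite{KOWZ}, as invariants of exact polymorphisms.

\begin{remark}
The payoff $1-\eta$ in Theorem~\ref{thm:main} keeps the promise apart from the objective. Our proof does not cover CSPs in which all payoffs are $0$ or $1$ and there is no separate promise, which is the setting of~\cite{BKM1}. We leave that case open.
\end{remark}

\begin{remark}
The only recent result we use is the $d$-to-$1$ theorem, stated as Theorem~\ref{thm:dto1}, whose proofs are at present preprints. It enters as a black box in the hardness direction, and any fixed $d$ suffices.
\end{remark}

\section{Winding Numbers of Tables}\label{sec:wind}
After fixing notation, we define a distribution on linear relations between long code queries. We then show that, in a game of small value, tables that respect these relations have winding numbers.

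\subsection{Preliminaries}
\begin{definition}
A $d$-to-$1$ game is an edge-weighted bipartite graph on $\cU\cup\cV$, with a label set $\Sigma_z$ for each vertex $z$. Each edge $e=(u,v)$, where $u\in\cU$, carries a map $\pi_e:\Sigma_v\to\Sigma_u$ whose fibers have size at most $d$. A labeling $\ell$ satisfies $e$ if $\pi_e(\ell(v))=\ell(u)$. The value of the game is the largest fraction of weight satisfied by a labeling.
\end{definition}

\begin{theorem}[\cite{FMW}; see also \cite{2to1}]\label{thm:dto1}
For $d=4$ and every $\zeta>0$, it is NP-hard to distinguish $d$-to-$1$ games of value $1$ from those of value at most $\zeta$, with label sets whose size depends only on $\zeta$.
\end{theorem}

Fix such a $d$ and put $h=d+4$. A \emph{random vertex} is the endpoint in $\cU$ of a random edge. Let $\T=\R/\Z$, let $\|\theta\|$ be the distance from $\theta$ to the nearest integer, and let $\mathrm{e}(\theta)=\exp(2\pi i\theta)$.

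Throughout, $\eps>0$ is a sufficiently small rational constant. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $d$ and on the fixed Diophantine system of Section~\ref{sec:claim}. An $o(1)$ term is bounded by a function of $\eps$ alone that tends to $0$ with $\eps$; in a conclusion, it may depend on the $o(1)$ terms in the hypothesis. ``Most'' means with probability $1-o(1)$. For $\T$-valued random variables, $Z\approx Z'$ means $\E\|Z-Z'\|=o(1)$. We apply Markov's inequality without comment.

A string of \emph{type} $t$ has independent bits, each equal to $1$ with probability $t$. An \emph{affine} function has the form $c+\theta\cdot y$ with $c,\theta_j\in\T$. The next lemma is derived from~\cite{HM} in Appendix~\ref{app:wind}.

\begin{lemma}\label{lem:swap}
Let $y_1,y_2$ be independent strings of type $t$, and obtain $y_3,y_4$ by exchanging their bits at a uniformly random set of positions. If $f$ is $\T$-valued and $f(y_1)+f(y_2)\approx f(y_3)+f(y_4)$, then $f(y_1)\approx g(y_1)$ for some affine $g$.
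\end{lemma}

\begin{observation}\label{obs:rough}
Let $r_t(\theta)=\bigl(t(1-t)\sum_j\|\theta_j\|^2\bigr)^{1/2}$, which obeys the triangle inequality. For $y$ of type $t$,
\[ |\E\,\mathrm{e}(\theta\cdot y)|^2=\prod_j\bigl(1-4t(1-t)\sin^2\pi\theta_j\bigr)\le\exp\bigl(-16\,r_t(\theta)^2\bigr). \]
Hence if $\theta\cdot y\approx c$ for a constant $c$, then $r_t(\theta)=o(1)$, and every subsum of $\theta\cdot y$ is also close to a constant in this sense.
\end{observation}

The next definition has two parameters: a large $R$, and a $\delta>0$ chosen small enough in terms of $R$ and $\eps$.

\begin{definition}
A \emph{smooth} function of type $t$ is a real function $c+\sum_i\theta_i(x_i-t)$ with $\max_i|\theta_i|\le\delta$ and $\sum_i\theta_i^2\le R$. We call $c$ its \emph{center}.
\end{definition}

\begin{observation}\label{obs:clt}
Consider $O(1)$ jointly distributed strings that are independent across positions. Let $Z$ be a combination of smooth functions of them, with coefficients of size $O(1)$, and let $Z$ have mean $c$ and standard deviation $s$. By Lindeberg's central limit theorem, if $\delta$ is small enough then $Z$ can be coupled with a Gaussian of the same mean and variance so that the two differ by at most $\eps$ with probability $1-\eps$. Therefore:
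\begin{enumerate}
\item If $\|Z\|=o(1)$ with probability $\Omega(1)$, then $\|c\|=o(1)$ and $s=o(1)$.
\item If $m\ge1$ and $Z-c\ge-m$ with probability $1-o(1)$, then $|Z-c|\le m+1$ with probability $1-o(1)$, and $s=O(m)$.
\end{enumerate}
\end{observation}

\subsection{Names and relations}
A \emph{name} is a triple $X=(z,t,x)$ consisting of a vertex $z$, a type $t\in[0,1)$ and a binary string $x$. The string is indexed by $\Sigma_z$ if $z\in\cV$, and by $\Sigma_z\times\Z_d$ if $z\in\cU$. In a random name of type $t$ at $z$, the string has type $t$. A labeling $\ell$ gives each name a value in $\{0,\dots,d\}$:
\[ X(\ell)=x_{\ell(z)}\quad(z\in\cV),\qquad X(\ell)=\sum_{s\in\Z_d}x_{\ell(z),s}\quad(z\in\cU). \]

For each edge $e=(u,v)$, fix a map $\iota:\Sigma_v\to\Z_d$ that is injective on every fiber of $\pi_e$. The \emph{shares} of $X=(u,t,x)$ along $e$ are the names $X^{(r)}=(v,t,x^{(r)})$, $r\in\Z_d$, where
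\[ x^{(r)}_j=x_{\pi_e(j),\,\iota(j)+r}. \]
Each share of a random name is a random name of the same type. If $\ell$ satisfies $e$, then $X(\ell)=\sum_rX^{(r)}(\ell)$.

Fix a modulus $D$. Types will be multiples of $1/D$, added modulo $1$, and a set $\cS$ of $O(1)$ types is \emph{special}. Let $\mu$ be the equal mixture of the uniform distribution on all types and the uniform distribution on $\cS$.

\begin{definition}
A \emph{random relation} at $u\in\cU$ is drawn as follows. Pick $t',t''\sim\mu$ independently, pick $t$ uniformly from the list $t',t'',t'+t''$, and pick a random edge $e=(u,v)$ at $u$. Then output one of the following, each with probability $1/3$.
\begin{itemize}
\item \emph{Sum:} $X_1+X_2-X_3=d\chi$, where $\chi\in\{0,1\}$ is the carry in $t'+t''$. The names are at $u$ and have types $t',t'',t'+t''$. At each position, pick a uniform point of $\T$ and record whether it lies in the arc of length $t'$ starting at $0$, the arc of length $t''$ starting at $t'$, and the arc of length $(t'+t'')\bmod 1$ starting at $0$.
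\item \emph{Share:} $X-\sum_rX^{(r)}=0$, for a random name $X$ of type $t$ at $u$.
\item \emph{Swap:} $Y_1+Y_2-Y_3-Y_4=0$, for names of type $t$ at $v$ drawn as in Lemma~\ref{lem:swap}.
\end{itemize}
We write a relation as $\sum_l\sigma_lX_l=d\chi$, with signs $\sigma_l$, and we denote the law of $t$ by $\nu$.
\end{definition}

Every relation has at most $h$ terms and holds under a labeling that satisfies all edges. Every type has $\nu$-measure $\Omega(1/D)$, and every type in $\cS$ or $\cS+\cS$ has $\nu$-measure $\Omega(1)$.

\subsection{Windings}
A \emph{table} is a function on the set of all names.

\begin{definition}
Let $f$ be a $\T$-valued table and let $u\in\cU$.
\begin{itemize}
\item $f$ is \emph{additive} at $u$ if $\sum_l\sigma_lf(X_l)\approx0$ for a random relation at $u$.
\item $f$ is \emph{tame} at $u$ if, for most $t\sim\nu$ and edges $(u,v)$, we have $f(v,t,y)\approx c+\theta\cdot y$ for an affine function with $\sum_j\|\theta_j\|^2\le R/(2d^2)$.
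\item $f$ has \emph{winding} $n\in\Z_D$ at $u$ if there are smooth functions $L_t$, with centers congruent to $nt$ modulo $1$, such that $f(u,t,x)\approx L_t(x)$ for $t\sim\nu$ and $x$ of type $t$.
\end{itemize}
\end{definition}

\begin{observation}\label{obs:add}
Let $f_1,\dots,f_m$ have windings $n_1,\dots,n_m$ at $u$, where $m$ and the integers $b_1,\dots,b_m$ have size $O(1)$. Let $X$ be a random name at $u$ of uniformly random type. Suppose that $\|\sum_lb_lf_l(X)\|=o(1)$ for most $X$, or that this holds with probability $\Omega(1)$ and $D>1/\eps$ is prime. Then $n=\sum_lb_ln_l$ is $0$ modulo $D$.
\end{observation}
\begin{proof}
Replace the tables by their smooth approximations and apply Observation~\ref{obs:clt} to each type. We get $\|nt\|=o(1)$ for most $t$, or for an $\Omega(1)$ fraction of $t$, respectively. If $n\not\equiv0$, then $nt$ is uniform on a nontrivial subgroup of $\T$, which has order $D$ when $D$ is prime. This is a contradiction in either case.
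\end{proof}

The next two propositions are the only places where the value of the game is used. They are proved in Appendix~\ref{app:wind}.

\begin{proposition}\label{prop:wind}
Let $\xi>0$, and let the value of the game be small enough in terms of $\eps,R,\delta,\xi$. Every $\T$-valued table $f$ has an \emph{exceptional} set of vertices, of probability at most $\xi$, outside which the following holds: if $f$ is additive and tame at $u$, then $f$ has a winding at $u$.
\end{proposition}

Call a real table $F$ \emph{$(N,s)$-additive} at $u$ if $|\sum_l\sigma_lF(X_l)-\chi N|\le s$ for most relations at $u$. We refer to $N$ as its total.

\begin{proposition}\label{prop:real}
Let $W\ge1$ and $\xi>0$. Let $R$ be large enough in terms of $\eps,D,W$, and let the value of the game be small enough in terms of all these parameters and $\delta$. If $F$ is a real table with $|F|\le W$, and $|N|\le W$, then the following hold for all $u$ outside an exceptional set of probability at most $\xi$.
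\begin{enumerate}
\item[(a)] If $N\in\Z$ and $F$ is $(N,\eps)$-additive at $u$, then $F\bmod1$ has winding $N$ at $u$.
\item[(b)] If $F$ is integer valued and $(N,0)$-additive at $u$, with $N\in\Z$ and $|N|<D$, then $N=0$.
\item[(c)] Put $\lambda=h/\eps$. If $F$ is $(N,h)$-additive at $u$, then for each $t\in\cS\cup(\cS+\cS)$ there is a smooth $Z_t$ with center $0$ such that $|F(u,t,x)-Nt-\lambda Z_t(x)|\le\lambda$ for most $x$ of type $t$.
\end{enumerate}
\end{proposition}

\section{Uncomputability of the Approximation Threshold}
We first formulate the statement that the prover must establish. We then design tests for a proof made of integers, and compile them into a verifier over a finite alphabet. The last subsection amplifies the gap.

\subsection{A Diophantine claim}\label{sec:claim}
The theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{Mat} says that every recursively enumerable set is Diophantine. Introducing unknowns for intermediate results, we obtain a fixed system $\Psi$ of equations of the forms
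\[ a_i=1,\qquad a_i+a_j=a_l,\qquad a_ia_j=a_l \]
in nonnegative integers $a_1,\dots,a_k$, and a computable map $M\mapsto w>2d$, such that $M$ halts if and only if $\Psi$ has a solution with $a_1=w$.

Given $w$, put $C=\max(w+1,\lceil5h/\eps\rceil)$. Say that integers $n_0,\dots,n_k$ \emph{encode a solution} if $n_0>0$ and the quotients $a_i=\lfloor n_i/n_0\rfloor$ solve $\Psi$ with $a_1=w$. For $b\in\{0,1\}$, consider the claim
\[ \Phi_b(N,m,n_0,\dots,n_k):\qquad N\ge1,\quad m\ge bC,\quad\text{and $n_0,\dots,n_k$ do not encode a solution.} \]
A \emph{linear condition} is a disjunction of $O(1)$ systems, each consisting of $O(1)$ linear equations with integer coefficients of size $O(1)$ and integer constant terms of size at most $C$.

\begin{lemma}\label{lem:claim}
There are $O(1)$ auxiliary unknowns, some of them grouped into triples $p=(p_1,p_2,p_3)$, and linear conditions $\mathcal{L}_0,\mathcal{L}_1$ on these and on $N,m,n_0,\dots,n_k$, with the following properties.
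\begin{enumerate}
\item An integer solution of $\mathcal{L}_b$ with $p_3=p_1p_2$ for every triple satisfies $\Phi_b$.
\item If $\Phi_b$ holds, $N\ge C$ and $0\le m,n_i\le N$, then there is such a solution with all auxiliary unknowns in $[0,O(N)]$. It can be found in expected time polynomial in $\log N$.
\end{enumerate}
\end{lemma}
\begin{proof}
An inequality says that a difference is a sum of four squares, and $\neq$ is a disjunction of two strict inequalities. For the last part of $\Phi_b$, require that $n_0=0$, or that there are $a_i$ with $0\le n_i-a_in_0<n_0$ for which $a_1\ne w$ or some equation of $\Psi$ fails. To avoid large products, express the failure of $a_ia_j=a_l$ as
\[ (a_i=0\wedge a_l\ne0)\ \vee\ \exists s\,\bigl(0\le a_l-sa_i<a_i\ \wedge\ (s\ne a_j\vee a_l\ne sa_i)\bigr). \]
Give each product that occurs its own triple, tied to the other unknowns by linear equations, and pass to disjunctive normal form. This gives the first property.

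For the second, satisfy a true disjunct in the natural way and set unused unknowns to $0$. All numbers involved, including the products, lie in $[0,O(N)]$. Representations by four squares can be found in expected polynomial time~\cite{RS86}.
\end{proof}

\subsection{Registers}\label{sec:reg}
Let $K$ be an integer that is a sufficiently large constant multiple of $C/\eps$. The reduction will choose a large prime $D_1$ and positive types $t_0,\dots,t_k\le1/3$ that are multiples of $1/D_1$. Put $\tau=K/D_1$ and $D_2=D_1^3$. A \emph{$D_1$-relation} uses modulus $D_1$ and special set $\{1/D_1\}$. A \emph{$D_2$-relation} uses modulus $D_2$ and special set $\{\tau,t_0,\dots,t_k\}$.

A \emph{register} is a formal integer unknown indexed by a tuple of names. Let $\Lambda$ denote a tuple $(U,S,X_0,\dots,X_k)$. The registers are $N(U)$ and $F(U,X)$, a copy for each $\Lambda$ of every auxiliary unknown of Lemma~\ref{lem:claim}, and $A_p(\Lambda,X)$ and $G_p(\Lambda,X)$ for each triple $p$. The proof also contains bits $\zero(U)$, $\sm(U,S)$ and $\lrg(U,S)$.

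Given a name $U$, a \emph{register test} is drawn as follows. Pick a random vertex $u$ and independent random names $S,X_0,\dots,X_k$ at $u$, of types $\tau,t_0,\dots,t_k$. This determines $\Lambda$. Then pick one of the following three conditions uniformly.
\begin{itemize}
\item \emph{Coordinates.} For a random $D_2$-relation $\sum_l\sigma_lY_l=d\chi$ at $u$,
\[ \Bigl|\sum_l\sigma_lF(U,Y_l)-\chi N(U)\Bigr|\le h\,(1-\zero(U)). \]
\item \emph{Claim.} The registers $N(U),F(U,S),F(U,X_0),\dots,F(U,X_k)$ and the auxiliary registers of $\Lambda$ satisfy $\mathcal{L}_b$, where $b=\lrg(U,S)\,(1-\zero(U))$.
\item \emph{Multiplication.} For a random triple $p$, and a random $D_2$-relation $\sum_l\sigma_lY_l=d\chi$ at an independent random vertex, there is an integer $j$ with $|j|\le h$ such that
\[ \sum_l\sigma_lA_p(\Lambda,Y_l)-\chi\,p_1(\Lambda)=j,\qquad \sum_l\sigma_lG_p(\Lambda,Y_l)-\chi\,p_3(\Lambda)=j\,p_2(\Lambda). \]
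\end{itemize}
Once the bits have been read, each of these is a linear condition on $O(1)$ registers. A \emph{random register} for $U$ is a uniformly random register of a random register test.

\subsection{PCP verifier}
The actual proof contains the three kinds of bits, a table $\one$ with values in $[0,1]$, and a $\T$-valued table $f_\rho$ for each register $\rho$. All table entries are multiples of $1/K$.

The verifier picks a random name $U$ of type $\tau$ at a random vertex, and an independent random vertex $u_0$. It then performs one of five tests, chosen uniformly.
\begin{enumerate}
\item \emph{Scale.} For $i=1,2,3$, pick an independent random vertex, and names $S_{i,1},\dots,S_{i,K}$ of type $1/D_1$ at it with disjoint supports, independently across positions. Let $U_i$ be their union, a name of type $\tau$. Accept if, for some ordering $(i,i',i'')$ of $1,2,3$, we have $\lrg(U_{i'},U_{i''})=1$, and $\sm(U_{i'},S_{i,j})=1$ for at least half of the $j$.
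\item \emph{Unit.} Pick a $D_1$-relation at $u_0$. Accept if $|\sum_l\sigma_l\one(X_l)-\chi|\le\eps/C$.
\item \emph{Additivity.} Pick a random register $\rho$ for $U$ and a $D_1$-relation at $u_0$. Accept if $\|\sum_l\sigma_lf_\rho(X_l)\|\le\eps$.
\item \emph{Continuity.} Pick a random register $\rho$ for $U$, and a type $t$ and edge $(u_0,v)$ as in a $D_1$-relation. Pick random names $S$ of type $1/D_1$ at $u_0$ and $Y$ of type $t$ at $v$. Obtain $Y'$ by resampling the bits of $Y$ on the support of the share $S^{(0)}$. Accept if $\sm(U,S)=0$, or if both $\|f_\rho(S)\|\le\eps$ and $\|f_\rho(Y)-f_\rho(Y')\|\le\eps$.
\item \emph{Arithmetic.} Pick a register test for $U$ and read its bits. Pick a random name $X$ at $u_0$ whose type is a uniform multiple of $1/D_1$. Accept if, in some disjunct, every equation $\sum_lb_l\rho_l=c$ satisfies $\|\sum_lb_lf_{\rho_l}(X)-c\cdot\one(X)\|\le\eps$.
\end{enumerate}

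The verifier defines a template $(\bA_0,\bB_0)$. Each query consists of one of $O(1)$ kinds and a tuple of names, which we pad to a common length $m_0$. These tuples are the variables of the instance. A label in $\bB_0$ lists an answer for each kind of query. A label in $\bA_0$ is an element of $\{0,\dots,d\}^{m_0}$, with one \emph{slot} for each name.

There is a relation symbol for each shape of test. The shape records the kinds of the queries, which slots carry the same name in the description above, the kinds of relations used, and their carries. In $\bB_0$ the symbol means that the test accepts. In $\bA_0$ it means that the slots satisfy the following linear \emph{side conditions}:
\begin{itemize}
\item slots carrying the same name are equal;
\item the relation $\sum_l\sigma_lX_l=d\chi$ being checked, if there is one, holds;
\item $\sum_jS_{i,j}=U_i$ in Test 1, and $|Y-Y'|\le S$ in Test 4.
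\end{itemize}
There are finitely many shapes. They involve neither the game nor $D_1$ nor the types, so the template is computable from $w$. The \emph{linear program} of an arbitrary instance has an unknown in $[0,d]$ for each slot of each variable, and imposes the side conditions.

\begin{lemma}[Completeness]\label{lem:compl}
If the game has value $1$, then the verifier's instance is satisfiable in $\bA_0$.
\end{lemma}
\begin{proof}
Take a labeling $\ell$ that satisfies all edges, and put $X(\ell)$ in every slot carrying the name $X$.
\end{proof}

The next two lemmas are proved in Appendix~\ref{app:pcp}.

\begin{lemma}[Rounding]\label{lem:round}
For every $M$ there is a homomorphism from $\bA_0$ to $\bB_0$. If $M$ does not halt, then every rational solution of the linear program of any instance can be rounded in expected polynomial time to an assignment satisfying all constraints in $\bB_0$.
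\end{lemma}

\begin{lemma}[Soundness]\label{lem:sound}
If $M$ halts, then there are $D_1,t_0,\dots,t_k$ and $\zeta>0$ such that, for every game of value at most $\zeta$, every proof is rejected with probability at least $\eps/5$.
\end{lemma}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:promise}]
Pad the relations of $(\bA_0,\bB_0)$ to a common arity $q$. Given an instance, consider the game in which one prover labels all positions of a random constraint and the other labels the variable at a random position. They win if the first answer satisfies the constraint in $\bB_0$ and the two answers agree. If the instance has value at most $1-\eps/5$, this game has value at most $1-\eps/(5q)$. By the parallel repetition theorem~\cite{Raz}, the value of the $r$-fold repetition decays exponentially in $r$, at an explicit rate depending only on this bound and on the number of answers. So we can compute from $w$ and $\eta$ an $r$ that makes the value at most $\eta$.

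Let $(\bA,\bB)$ be the template of the repeated game. In each structure, a label is a list of $rq$ old labels. There is a binary relation for each choice of $r$ old relations and $r$ positions. It requires that the $r$ blocks of the first label satisfy the chosen relations, and that their chosen entries equal the first $r$ entries of the second label. The homomorphism of Lemma~\ref{lem:round} extends entrywise.

Any instance of $(\bA,\bB)$ can be turned into an instance of $(\bA_0,\bB_0)$ by splitting each variable into $rq$ variables and identifying those required to agree. This preserves satisfying assignments in both structures, so part 1 follows from Lemma~\ref{lem:round}.

If $M$ halts, the parameters of Lemma~\ref{lem:sound} are constants, so the verifier's instance and its repetition can be built in polynomial time. Part 2 follows from Theorem~\ref{thm:dto1} and Lemmas~\ref{lem:compl} and~\ref{lem:sound}.
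\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let the domain of $\Gamma$ be the disjoint union of the domains of $\bA$ and $\bB$. For each relation symbol, pay $1$ on its pairs in $\bA$, pay $1-\eta$ on its pairs in $\bB$, and pay $0$ otherwise. An instance has value $1$ exactly when it is satisfiable in $\bA$.

If $M$ does not halt, feasibility of the linear program distinguishes value $1$ from value less than $1-\eta$. If $M$ halts, apply the homomorphism to all labels from $\bA$ in an assignment. Every constraint with positive payoff becomes satisfied in $\bB$, so the {\sc No} instances of Theorem~\ref{thm:promise} have value at most $\eta$. Unless ${\rm P}={\rm NP}$, this gives $\alpha(\Gamma)\le\eta$. An algorithm for $\alpha$ with error less than $1/2-\eta$ would therefore decide the halting problem.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BBKO} L.~Barto, J.~Bul\'in, A.~Krokhin, and J.~Opr\v{s}al. Algebraic approach to promise constraint satisfaction. \emph{J. ACM}, 68(4), 2021.
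\bibitem{BKM1} A.~Bhangale, S.~Khot, and D.~Minzer. On approximability of satisfiable $k$-CSPs: I. In \emph{STOC}, 2022.
\bibitem{BKM5} A.~Bhangale, S.~Khot, and D.~Minzer. On approximability of satisfiable $k$-CSPs: V. In \emph{STOC}, 2025.
\bibitem{BLR} M.~Blum, M.~Luby, and R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. Syst. Sci.}, 47(3), 1993.
\bibitem{Bul} A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In \emph{FOCS}, 2017.
\bibitem{FMW} Y.~Fei, D.~Minzer, and S.~Wang. On the hardness of $4$-to-$1$ games with perfect completeness. arXiv:2610.12378, 2026.
\bibitem{GS} V.~Guruswami and A.~K. Sinop. Improved inapproximability results for maximum $k$-colorable subgraph. arXiv:0910.2271, 2009.
\bibitem{HM} A.~Harrow and A.~Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{J. ACM}, 60(1), 2013.
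\bibitem{Has01} J.~H{\aa}stad. Some optimal inapproximability results. \emph{J. ACM}, 48(4), 2001.
\bibitem{Hyers} D.~H. Hyers. On the stability of the linear functional equation. \emph{Proc. Natl. Acad. Sci. USA}, 27, 1941.
\bibitem{Khot02} S.~Khot. On the power of unique 2-prover 1-round games. In \emph{STOC}, 2002.
\bibitem{KTW} S.~Khot, M.~Tulsiani, and P.~Worah. A characterization of approximation resistance. arXiv:1305.5500, 2013.
\bibitem{KOWZ} A.~Krokhin, J.~Opr\v{s}al, M.~Wrochna, and S.~\v{Z}ivn\'y. Topology and adjunction in promise constraint satisfaction. \emph{SIAM J. Comput.}, 52(1), 2023.
\bibitem{Lar} A.~Larrauri. Ineffectiveness for search and undecidability of PCSP meta-problems. arXiv:2504.04639, 2025.
\bibitem{Mat} Y.~Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.
\bibitem{2to1} OpenAI. Perfect completeness for 2-to-1 games. Preprint, github.com/openai/math, September 2026.
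\bibitem{UG} OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, September 2026.
\bibitem{RS86} M.~Rabin and J.~Shallit. Randomized algorithms in number theory. \emph{Comm. Pure Appl. Math.}, 39, 1986.
\bibitem{Rag08} P.~Raghavendra. Optimal algorithms and inapproximability results for every CSP? In \emph{STOC}, 2008.
\bibitem{RS09} P.~Raghavendra and D.~Steurer. How to round any CSP. In \emph{FOCS}, 2009.
\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27(3), 1998.
\bibitem{Zhuk} D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM}, 67(5), 2020.
\end{thebibliography}

\appendix

\section{Proofs from Section~\ref{sec:wind}}\label{app:wind}

\subsection{Proof of Lemma~\ref{lem:swap}}
\begin{proof}
Let $\psi$ be a unit vector in a tensor product of $n$ Hilbert spaces. For $J\subseteq\{1,\dots,n\}$, let $\mathrm{Sw}_J$ exchange the factors in $J$ between two copies of the space. Harrow and Montanaro~\cite{HM} prove that if the average over $J$ of $\langle\psi\otimes\psi,\mathrm{Sw}_J(\psi\otimes\psi)\rangle$ is $1-\gamma$, then $|\langle\psi,\phi\rangle|^2\ge1-O(\gamma)$ for some product unit vector $\phi$. The implied constant is absolute.

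Take $\psi(y)=\sqrt{\Pr[y]}\,\mathrm{e}(f(y))$. Swapping preserves the product measure, so the average above equals $\E\,\mathrm{e}(f(y_1)+f(y_2)-f(y_3)-f(y_4))=1-o(1)$. After adjusting the phase of $\phi$, it is within $o(1)$ of $\psi$ in Euclidean norm. Since $\phi$ is a product, we can write $\phi(y)=|\phi(y)|\,\mathrm{e}(g(y))$ with $g$ affine. The inequality
\[ |\psi(y)|\cdot|\mathrm{e}(f(y))-\mathrm{e}(g(y))|\le2|\psi(y)-\phi(y)| \]
now gives $f\approx g$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:wind}}
\begin{proof}
For each $v\in\cV$ and type $t$, fix an affine function closest to $f(v,t,\cdot)$ in mean among those with $\sum_j\|\theta_j\|^2\le R/(2d^2)$. Let $H_{v,t}$ be the set of $j$ with $\|\theta_j\|>\delta/d$. Then $|H_{v,t}|\le R/\delta^2$.

Say that edges $e=(u,v)$ and $e'=(u,v')$ \emph{collide} at $t$ if $\pi_e(H_{v,t})$ meets $\pi_{e'}(H_{v',t})$. Fix $t$. Label each $v$ by a random element of $H_{v,t}$, and label each $u$ by projecting an independent random element of $H_{v',t}$ along a random edge $(u,v')$. Use arbitrary labels where a set is empty. This labeling shows that two random edges at a random vertex collide with probability at most $(R/\delta^2)^2$ times the value of the game.

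Call $u$ exceptional if its collision probability, averaged over $t\sim\nu$, exceeds $\eps$. When the value is small enough, these vertices have probability at most $\xi$.

Now let $f$ be additive and tame at a vertex $u$ that is not exceptional. For most pairs $(t,e)$, the share relation and tameness give
\[ f(u,t,x)\approx\sum_rf(v,t,x^{(r)})\approx c^e+\sum_{i,s}\theta^e_i\,x_{i,s},\qquad\text{where }\theta^e_i=\sum_{j\in\pi_e^{-1}(i)}\theta_j. \]
By Cauchy--Schwarz, $\sum_{i,s}\|\theta^e_i\|^2\le R/2$. For most $t$ we can choose two such edges $e,e'$ that do not collide. Then for every $i$, at least one of $\|\theta^e_i\|$ and $\|\theta^{e'}_i\|$ is at most $\delta$.

The two approximations of $f(u,t,\cdot)$ are close to each other. By Observation~\ref{obs:rough}, we may therefore replace $\theta^e_i$ by $\theta^{e'}_i$ wherever $\|\theta_i^e\|>\delta$, at the price of a change in the constant term and an error of $o(1)$. Lifting the coefficients to $[-\delta,\delta]$ gives a smooth $L_t$ with $f(u,t,x)\approx L_t(x)$. Put $L_t=0$ for the remaining types, and let $c_t$ be the center of $L_t$.

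The sum relation and Observation~\ref{obs:clt} give
\begin{equation}\label{eq:blr}
c_{t'}+c_{t''}\approx c_{t'+t''}\qquad(t',t''\sim\mu).
\end{equation}
This remains true when one or both of $t',t''$ are uniform. Let $g(t)=\mathrm{e}(c_t)$. For uniform $t',t''$,
\[ \E\bigl[g(t')g(t'')\overline{g(t'+t'')}\bigr]=\sum_{n\in\Z_D}|\hat g(n)|^2\,\hat g(n) \]
has real part $1-o(1)$. By Parseval's identity, some $n$ has $\mathrm{Re}\,\hat g(n)\ge1-o(1)$, so $c_t\approx nt$ for uniform $t$.

Applying~\eqref{eq:blr} with $t''$ uniform extends this to $t\sim\mu$, and applying it once more extends it to $t\sim\nu$. So the centers can be replaced by $nt$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:real}}
\begin{proof}
For $X=(z,t,x)$, put $\bar t(X)=t$ if $z\in\cU$ and $\bar t(X)=t/d$ if $z\in\cV$. Every relation has $\sum_l\sigma_l\bar t(X_l)=\chi$. So $F'=F-N\bar t$ is $(0,s)$-additive wherever $F$ is $(N,s)$-additive, and $|F'|\le2W$.

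Let $\beta_0=1$ in case (a) and $\beta_0=1/\lambda$ in case (c). Put
\[ m=\lceil\log_2(2W/\eps)\rceil,\qquad Q=\bigl\lceil4W+2\sqrt{R/\eps}\,\bigr\rceil. \]
The exceptional set is the union of those given by Proposition~\ref{prop:wind} for the tables $2^{-i}(j/Q)\beta_0F'\bmod1$, where $0\le i\le m$, $1\le j\le Q$ and $\beta_0$ takes either value. Its probability can be made at most $\xi$.

We claim that $\beta F'$ has winding $0$ at $u$ for each $\beta=(j/Q)\beta_0$. Let $f_i=2^{-i}\beta F'\bmod1$. These tables are all additive at $u$, with the same error bound.

For most $(t,e)$, the swap relation holds for $F'$, up to its tolerance, with probability $1-o(1)$. Fix such a pair. Lemma~\ref{lem:swap} approximates each $f_i(v,t,\cdot)$ by an affine function with coefficients $\theta^{(i)}$. We may take $\theta^{(m)}=0$, since $\|f_m\|\le\eps$ everywhere. As $f_i=2f_{i+1}$, Observation~\ref{obs:rough} gives
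\[ r_t(\theta^{(i)})\le2r_t(\theta^{(i+1)})+1, \]
and hence $r_t(\theta^{(i)})\le2^m$. If $t\ne0$ then $t(1-t)\ge1/(2D)$, and if $t=0$ we may take all coefficients to be zero. So every $f_i$ is tame once $R\ge4d^2D\,4^m$.

By Proposition~\ref{prop:wind}, each $f_i$ has a winding $n_i$. Observation~\ref{obs:add} gives $n_m=0$ and $n_i=2n_{i+1}$. These identities are exact, so no error accumulates, and the claim follows.

For (a), take $\beta=1$ and add back $Nt$. For (b), part (a) says that the zero table has winding $N$, so $N\equiv0\pmod D$ by Observation~\ref{obs:add}.

For (c), fix $t\in\cS\cup(\cS+\cS)$ and let $H=F'(u,t,\cdot)/\lambda$. Since $\nu(t)=\Omega(1)$, the claim gives smooth functions $Z^j$ with center $0$ such that $(j/Q)H\approx Z^j$ for each $1\le j\le Q$. Put $Z^0=0$. By Observation~\ref{obs:clt}, there is a $\gamma=o(1)$ such that $Z^i+Z^j-Z^{i+j}$ has $L^2$ norm at most $\gamma$ whenever $i+j\le Q$.

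Let $\psi_j=Z^j-(j/Q)Z^Q$, and let $s$ be the largest $L^2$ norm of a $\psi_j$, attained at $j$. If $2j\le Q$, comparison with $\psi_{2j}$ gives $2s\le s+\gamma$. Otherwise $\psi_{Q-j}$ has norm at least $s-\gamma$, because $\psi_Q=0$, and comparison with $\psi_{2(Q-j)}$ gives $2(s-\gamma)\le s+\gamma$. In both cases $s\le3\gamma$. Hence
\[ (j/Q)(H-Z^Q)\approx0\qquad\text{for every }1\le j\le Q. \]

By Chebyshev's inequality, $|H-Z^Q|\le Q/2$ with probability at least $1-\eps$. For a real $y$ with $1\le|y|\le Q/2$, summing a geometric series shows that the average of $1-\cos(2\pi jy/Q)$ over $1\le j\le Q$ is at least $1/2$. Averaging the last display over $j$ therefore gives $|H-Z^Q|\le1$ with probability $1-o(1)$. Take $Z_t=Z^Q$.
\end{proof}

\section{Analysis of the PCP verifier}\label{app:pcp}

\subsection{Proof of Lemma~\ref{lem:round}}
\begin{proof}
Take a rational solution of the linear program. Let $\langle X\rangle\in[0,1]$ be the value of the slot $X$ divided by $d$, and let $\Delta$ be a common denominator of these numbers. Define the bits by
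\[ \zero(U)=[\langle U\rangle=0],\qquad \sm(U,S)=[\langle S\rangle\le2\langle U\rangle/K],\qquad \lrg(U,S)=[\langle S\rangle\ge\langle U\rangle]. \]
Put $N(U)=\lceil C/\langle U\rangle\rceil$ if $\langle U\rangle>0$, and $N(U)=C\Delta$ otherwise. Put $F(U,X)=\lfloor N(U)\langle X\rangle\rfloor$.

Then $N(U)\ge C$, and $F(U,S)\ge C$ whenever $\lrg(U,S)=1$ and $\zero(U)=0$. If $M$ does not halt, no tuple encodes a solution, so the relevant claim $\Phi_b$ holds for every $\Lambda$. Choose the auxiliary registers by Lemma~\ref{lem:claim}, reusing the same choice whenever the same slot values recur. Put
\[ A_p(\Lambda,X)=\lfloor p_1(\Lambda)\langle X\rangle\rfloor,\qquad G_p(\Lambda,X)=p_2(\Lambda)\,A_p(\Lambda,X). \]

The side conditions give $\sum_l\sigma_l\langle X_l\rangle=\chi$ for each relation being checked. Taking floors changes such a sum by at most $h$, and for $F$ it changes nothing when $\zero(U)=1$. So every register test holds. Every register associated with $U$ has size $O(N(U))$.

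Let $\one(X)$ be $\langle X\rangle$, and let $f_\rho(X)$ be $n\langle X\rangle\bmod1$, where $n$ is the value of $\rho$. Round both to multiples of $1/K$. Tests 2, 3 and 5 hold exactly before this rounding, and within their tolerances after it.

In Test 1, order the $U_i$ by value. At least half of the parts $S_{i,j}$ of the smallest one have value at most $2\langle U_i\rangle/K$, so the test accepts.

In Test 4, suppose $\sm(U,S)=1$. If $\langle U\rangle=0$ then $\langle S\rangle=0$. Otherwise $N(U)\le2C/\langle U\rangle$, so $|n|\langle S\rangle=O(C/K)\le\eps/2$. Since $|\langle Y\rangle-\langle Y'\rangle|\le\langle S\rangle$, the test accepts in both cases.

All numbers have polynomial bit length, which proves the second statement.

For the first statement, apply the same rules to labels of $\bA_0$, with $\Delta=d$. Now $F(U,X_0)$ is either $0$ or at least $N(U)/(2d)$. So all quotients are at most $2d<w$, and no solution is encoded, whether or not $M$ halts. The rules therefore define a homomorphism.
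\end{proof}

\subsection{Proof of Lemma~\ref{lem:sound}}
\begin{proof}
Let $a_1=w,a_2,\dots,a_k$ solve $\Psi$. Put $t_0^*=1/(4+4\max_ia_i)$ and $t_i^*=(a_i+\frac12)t_0^*$ for $i\ge1$. Let $t_i$ be the multiple of $1/D_1$ nearest to $t^*_i$.

We choose the prime $D_1$ large in terms of $\eps,C,K$ and the $a_i$. We then choose $R$ large, $\delta$ small and $\zeta$ small, in this order. Proposition~\ref{prop:real} is used with $W=D_1^2$, and both propositions with $\xi=\eps/(2C+1)$.

Suppose that the game has value at most $\zeta$ and that some proof is rejected with probability less than $\eps/5$. Then each of the five tests rejects with probability less than $\eps$.

\paragraph{Fixing the scale.}
Let $s(U)$ be the probability that $\sm(U,S)=1$ for a random name $S$ of type $1/D_1$ at a random vertex. Let $l(U)$ be the probability that $\lrg(U,S)=1$ for a random name of type $\tau$ at a random vertex. The three blocks in Test 1 are independent and have six orderings, so
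\[ \E_U[s(U)\,l(U)]\ge(1-\eps)/12\ge1/13. \]
Thus $s(U),l(U)\ge1/26$ with probability at least $1/26$. Fix such a $U$ for which Tests 2--5 reject with conditional probability $o(1)$.

An $\Omega(1)$ fraction of vertices $u_0$ have $\Pr_S[\sm(U,S)=1]=\Omega(1)$, where $S$ is drawn at $u_0$. Most vertices $u_0$ also have the following three properties: Tests 2--5 reject with conditional probability $o(1)$; $u_0$ is not exceptional for $f_\rho$, for most registers $\rho$; and $u_0$ is not exceptional for any of the tables $c\cdot\one$, with integer total $c$ and $|c|\le C$. Fix a vertex with all four properties.

\paragraph{Extracting integers.}
By Test 2 and Proposition~\ref{prop:real}(a), the table $c\cdot\one$ has winding $c$ at $u_0$ for each integer $|c|\le C$. By Test 3, $f_\rho$ is additive at $u_0$ for most $\rho$.

We next show that $f_\rho$ is tame at $u_0$ for most $\rho$. For most $(\rho,t,e)$, Lemma~\ref{lem:swap} gives $f_\rho(v,t,y)\approx c+\theta\cdot y$. By Test 4, for most such triples there is an $\Omega(1)$ fraction of $S$ conditional on which $\theta\cdot(Y-Y')\approx0$. If $t=0$, take $\theta=0$. Otherwise, let $J$ be the support of $S^{(0)}$. Conditional on $S$,
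\[ \E\,\mathrm{e}\bigl(\theta\cdot(Y-Y')\bigr)=\Bigl|\E\,\mathrm{e}\Bigl(\sum_{j\in J}\theta_jY_j\Bigr)\Bigr|^2. \]
So Observation~\ref{obs:rough} gives $\sum_{j\in J}\|\theta_j\|^2\le D_1$ for an $\Omega(1)$ fraction of $S$. This sum has mean $\sum_j\|\theta_j\|^2/D_1$, and its variance is at most its mean. Chebyshev's inequality yields $\sum_j\|\theta_j\|^2=O(D_1^2)$, which proves tameness when $R$ is large.

By Proposition~\ref{prop:wind}, most registers $\rho$ have a winding at $u_0$. Give $\rho$ the integer value $n(\rho)\in(-D_1/2,D_1/2)$ that represents it, and give the remaining registers the value $0$.

By Test 4 again, for most $\rho$ we have $\|f_\rho(S)\|\le\eps$ with probability $\Omega(1)$. The type $1/D_1$ is special, so Observation~\ref{obs:clt} gives $\|n(\rho)/D_1\|=o(1)$. That is, $|n(\rho)|=o(1)\cdot D_1$.

For most register tests, all the registers involved have these properties, and Test 5 accepts with probability at least $1/2$. Some disjunct is then accepted with probability $\Omega(1)$. By Observation~\ref{obs:add}, its equations hold modulo $D_1$. Both sides of each equation have size $o(1)\cdot D_1$, so the equations hold over $\Z$.

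We have thus assigned integers of size less than $D_1/2$ to all registers so that most register tests for $U$ hold. From now on we identify registers with their values.

\paragraph{Products.}
For most $\Lambda$, and each triple $p$, the multiplication test holds with probability $1-o(1)$. The integer table
\[ X\mapsto G_p(\Lambda,X)-p_2(\Lambda)\,A_p(\Lambda,X) \]
is then $(p_3-p_1p_2,0)$-additive at most vertices, for $D_2$-relations. The table and its total are bounded by $D_1^2<D_2$. Applying Proposition~\ref{prop:real}(b) at a vertex that is not exceptional gives $p_3(\Lambda)=p_1(\Lambda)p_2(\Lambda)$.

By Lemma~\ref{lem:claim}, the claim $\Phi_b$ is therefore true for most $\Lambda$. Write $N=N(U)$ and $F=F(U,\cdot)$. In particular $1\le N<D_1$. If $\zero(U)=1$, the coordinates test says that $F$ is $(N,0)$-additive at most vertices, which contradicts Proposition~\ref{prop:real}(b). So $\zero(U)=0$.

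\paragraph{Accuracy of the coordinates.}
Since $l(U)\ge1/26$, we can fix a vertex $u$, not exceptional for $F$, at which $\Pr_S[\lrg(U,S)=1]=\Omega(1)$, the table $F$ is $(N,h)$-additive, and the claim is true for most $\Lambda$. For $S$ of type $\tau$ at $u$, we then have $F(S)\ge0$ with probability $1-o(1)$ and $F(S)\ge C$ with probability $\Omega(1)$.

Let $Z_t$ be the functions given by Proposition~\ref{prop:real}(c). Let $\theta^t$ be the coefficient vector of $Z_t$, and write $|\cdot|$ for the Euclidean norm.

Nonnegativity gives $Z_\tau\ge-(N\tau/\lambda+1)$ for most $S$. Put $m=N\tau/\lambda+2$. By Observation~\ref{obs:clt}, $|Z_\tau|\le m$ for most $S$, and $\tau|\theta^\tau|^2=O(m^2)$. So for most $S$,
\[ F(S)\le N\tau+\lambda(m+1)=2N\tau+3\lambda. \]
Since $F(S)\ge C\ge5\lambda$ with probability $\Omega(1)$, it follows that $N\tau\ge\lambda$, and hence
\begin{equation}\label{eq:m}
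\lambda m\le3N\tau.
\end{equation}

The sum relation with types $\tau,t_i$ has probability $\Omega(1)$ and carry $0$. On it, $|Z_\tau+Z_{t_i}-Z_{\tau+t_i}|\le4$ with probability $1-o(1)$, so this combination has variance $O(1)$ by Observation~\ref{obs:clt}. Up to a constant, position $j$ contributes $\theta^\tau_j-\theta^{\tau+t_i}_j$ to it with probability $\tau$, and $\theta^{t_i}_j-\theta^{\tau+t_i}_j$ with probability $t_i$. The variance is therefore at least $\tau t_i|\theta^\tau-\theta^{t_i}|^2$. We conclude that
\[ \mathrm{Var}(Z_{t_i})\le t_i|\theta^{t_i}|^2\le2|\theta^\tau|^2+2t_i|\theta^\tau-\theta^{t_i}|^2=O(m^2/\tau). \]

By Chebyshev's inequality and~\eqref{eq:m}, most choices of $X_0,\dots,X_k$ at $u$ satisfy
\[ \Bigl|\frac{F(X_i)}{N}-t_i\Bigr|=O\Bigl(\frac{\lambda m}{N\sqrt{\eps\tau}}\Bigr)=O\bigl(\sqrt{\tau/\eps}\,\bigr)\qquad(0\le i\le k). \]
Recall that $\tau=K/D_1$ and $|t_i-t_i^*|\le1/D_1$. For large $D_1$, these bounds force $F(X_0)>0$ and $\lfloor F(X_i)/F(X_0)\rfloor=a_i$ for all $i\ge1$. So $F(X_0),\dots,F(X_k)$ encode a solution for most $\Lambda$ at $u$. This contradicts the claim $\Phi_b$.
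\end{proof}

\end{document}
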